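# Tarski's theory of the reals lies in the exponential counting hierarchy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that real sentences of length $L$ with $w$ quantifier blocks reduce, in time $L^{O(w^3)}$, to one fixed language in the counting hierarchy. Hence the full first-order theory of the reals lies in a fixed level of the exponential counting hierarchy, improving the EXPSPACE bound of 1986. Hence also the entire real polynomial hierarchy lies in a fixed level of the counting hierarchy, in analogy with Toda's theorem. Along the way we show that the roots of integer polynomials of unbounded degree can be approximated in uniform $\mathsf{TC}^0$.

## 1. Introduction

Let $\mathrm{Th}(\mathbb R)$ be the set of true first-order sentences of the ordered field of reals, with connectives $\neg,\wedge,\vee$. Let $\Sigma_w\mathbb R$ be the class of languages that reduce in polynomial time to the truth of prenex sentences with $w$ quantifier blocks, the first existential. The union of these classes is the *real polynomial hierarchy*.

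The counting hierarchy $\mathsf{CH}\subseteq\mathsf{PSPACE}$ is the union of the classes $\mathsf C_0\mathsf P=\mathsf P$ and $\mathsf C_{k+1}\mathsf P=\mathsf{PP}^{\mathsf C_k\mathsf P}$. Let $\mathsf C_k\mathsf{EXP}$ consist of the languages that many-one reduce in time $2^{\mathrm{poly}}$ to a language in $\mathsf C_k\mathsf P$. These classes form the *exponential counting hierarchy*, which is contained in $\mathsf{EXPSPACE}$.

### Previous results

- **The full theory.** To my knowledge, the best upper bound for $\mathrm{Th}(\mathbb R)$ has been $\mathsf{EXPSPACE}$, due to Ben-Or, Kozen and Reif [BKR]; see also Renegar [Re]. Berman [Be] proved hardness for alternating exponential time with linearly many alternations.
- **Fixed alternation.** For decades the best bound was $\mathsf{PSPACE}$ [Ca, Re]. In 2026, Andrews, Garg and Schost [AGS] placed complex feasibility in $\mathsf{CH}$. Meiburg [Me] then proved $\Sigma_1\mathbb R\subseteq\mathsf C_4\mathsf P$ and $\Sigma_w\mathbb R\subseteq\mathsf C_{9w+17}\mathsf P$ for each fixed $w$. OpenAI [OA] also placed existential–universal sentences in $\mathsf{CH}$. Since the known level grows with $w$, these results give no fixed level for the hierarchy or for the full theory.
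- **Root finding.** This problem is in $\mathsf{NC}$ by Neff [Nef], and in $\mathsf{TC}^0$ for each constant degree by Jeřábek [Je].

### New results

**Theorem 1.** There are a constant $c$, a language $\mathcal U\in\mathsf C_c\mathsf P$, and a deterministic algorithm with the following property. Given a prenex sentence $\Phi$ of length $L$ with $w\ge1$ quantifier blocks, the algorithm runs in time $L^{O(w^3)}$ and outputs a string that lies in $\mathcal U$ if and only if $\Phi$ is true. All constants are absolute.

**Corollary 2.**

1. $\mathrm{Th}(\mathbb R)\in\mathsf C_c\mathsf{EXP}$. So $\mathrm{Th}(\mathbb R)$ is not $\mathsf{EXPSPACE}$-complete unless $\mathsf{EXPSPACE}=\mathsf C_c\mathsf{EXP}$, in which case the exponential counting hierarchy collapses.
2. $\bigcup_w\Sigma_w\mathbb R\subseteq\mathsf C_c\mathsf P$.
3. If $\mathsf P=\mathsf{PP}$, then $\mathrm{Th}(\mathbb R)\in\mathsf{EXP}$.

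For (1), put the sentence in prenex form and use $w\le L$. For (2), fix $w$. For (3), note that $\mathsf P=\mathsf{PP}$ implies $\mathsf{CH}=\mathsf P$.

The proof has two by-products.

**Theorem 3.** There is a uniform $\mathsf{TC}^0$ function that, given the coefficient list of a nonconstant $P\in\mathbb Z[X]$ and $b$ in unary, outputs one $2^{-b}$-approximation to each distinct complex root of $P$. It also identifies the real roots and lists them in increasing order.

**Theorem 4.** For every $w\ge1$, deciding $\Sigma_w$ sentences remains $\Sigma_w\mathbb R$-complete when all quantifiers range over $[-1,1]$ and the matrix is a negation-free combination of strict inequalities.

Theorem 4 is the bounded-closed conjecture of Schaefer and Štefankovič [SŠ], where the cases $w\le2$ are recorded as known. Related compact normal forms appear in [MMMSS].

I do not compute $c$, and for small $w$ the levels in [Me] may be lower. The exact complexity of $\mathrm{Th}(\mathbb R)$, between Berman's lower bound and Corollary 2, remains open.

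### Method and credit

Haase, Kiefer and Lohrey [HKL] moved a Markov chain problem from $\mathsf{PSPACE}$ to $\mathsf{CH}$ by grouping exponentially long runs according to their Parikh vectors. The BEST theorem gives the size of each group as a small determinant times a ratio of factorials. The resulting sum is evaluated by exponentially scaled threshold circuits.

Section 4 applies this idea to the rewriting of monomials modulo a polynomial system. Together with Theorem 3, it gives short Boolean names to sample points of real algebraic sets. Sections 5 and 6 are the main new step. They turn a sentence into a finite game whose plays are *all* described by *one* polynomial equation. The algebra is therefore done once rather than once per block. The remaining alternations are Boolean, and Toda's argument [To, VV] removes them.

Several ingredients are borrowed:

- Coercive perturbation and the residue trace formula are classical [BPR, SS]. Meiburg combined them to obtain counting-hierarchy bounds.
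- Labelling real roots by sums of approximate signs also appears in [Me]. The rational sign approximation goes back to Newman [New].
- Constant-depth computation with symmetric functions of roots is due to Andrews and Wigderson [AW].
- Łojasiewicz inequalities are used to rewrite quantifiers in [SŠ].
- Lemma 8 combines a Clarke-type optimality condition [Cl] with the notion of a generating family from symplectic geometry.
- Restricting real quantifiers to finite sets goes back at least to [FR].

## 2. Standard tools

Throughout, $I=[-1,1]$, and $\mathsf{TC}^0$ is DLOGTIME-uniform. A *sparse* polynomial is a list of integer coefficients and exponent vectors, all in binary. A *dense* polynomial is its full array of coefficients.

**(T1) Arithmetic** [HAB]. Iterated addition, iterated multiplication, division, comparison and sorting of integers are in $\mathsf{TC}^0$. By Kronecker substitution, so are iterated sums and products of dense polynomials over $\mathbb Q(\mathrm i)$ in a fixed number of variables. Fractions need not be reduced.

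**(T2) Power sums.** We have
$$\prod_{k=1}^n(1-T\lambda_k)=\exp\Big(-\sum_{a\ge1}\frac{T^a}{a}\sum_{k=1}^n\lambda_k^a\Big).$$
Truncating the exponential or logarithmic series and using (T1), one converts between power sums and elementary symmetric functions in $\mathsf{TC}^0$. These quantities may themselves be dense polynomials in a fixed number of variables.

**(T3) Scaling** [ABKM; HKL, Section 3]. Call a string function $x\mapsto Y(x)$ *accessible* if its output is padded to length $2^{\mathrm{poly}(|x|)}$ and $\{(x,j):\text{bit }j\text{ of }Y(x)\text{ is }1\}$ is in $\mathsf{CH}$. Applying a $\mathsf{TC}^0$ function to an accessible function gives an accessible function. Indeed, gates have addresses of polynomial length, and each of the constantly many layers costs one $\mathsf{PP}$ oracle.

**(G1) Quartic normal form** [SŠ]. From a quantifier-free formula $\varphi(x)$ one computes in polynomial time an integer polynomial $q$ of degree at most 4 such that $\varphi(x)\iff\exists z\;q(x,z)=0$.

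**(G2) Elimination bounds** [BPR, Theorem 14.16]. There is an absolute integer $c_0\ge1$ with the following property. Consider a prenex formula with at most $w$ blocks and at most $n\ge2$ variables in total. Suppose its integer polynomials have degree at most $d\ge2$ and coefficients of at most $\tau$ bits. Put $\Lambda=n^{c_0w}$. Then the formula is equivalent to a quantifier-free formula whose integer polynomials have degree at most $d^\Lambda$ and coefficients of at most $\tau d^\Lambda$ bits.

In particular, if there is one free variable, Cauchy's bound shows that every nonzero boundary point of the defined set has modulus at least $2^{-\tau d^\Lambda-1}$. We use only these bounds and never perform the elimination.

**(G3) Tameness** [BPR, vdD].

- From a semialgebraic family of nonempty sets $Y_t$ one can choose $y(t)\in Y_t$ semialgebraically.
- A semialgebraic function of one variable is $C^1$ outside a finite set. If it is bounded, it has one-sided limits.
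- A real algebraic subset of $\mathbb R^n$ defined by equations of degree at most $d$ has at most $(2d)^n$ connected components. Each is connected by semialgebraic paths.

Consequently, a real polynomial of degree at most $d$ in $n$ variables takes at most $(2d)^n$ values at its real critical points.

## 3. Root finding: proof of Theorem 3

After scaling the roots by the absolute value of the leading coefficient, we may assume that $P$ is monic. Let $\rho_1,\dots,\rho_n$ be its roots, with multiplicity. Their moduli are at most $h$, where $h$ is one plus the largest modulus of a coefficient.

A nonzero difference of roots is an algebraic integer of degree at most $n^2$ whose conjugates have modulus at most $2h$. Its modulus is therefore at least $(2h)^{-n^2}$. Increase $b$ polynomially so that distinct roots are more than $10\varepsilon$ apart, where $\varepsilon=2^{-b}$.

**Step 1: summing over the roots.** Given dense polynomials $u(X,Y)$ and $v(X,Y)$, we can compute a numerator and a denominator of
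$$\sum_k \frac{u(X,\rho_k)}{v(X,\rho_k)}$$
in $\mathsf{TC}^0$, as follows. By (T2) we obtain polynomially many power sums of the $\rho_k$. By linearity, these give the first $n$ power sums of the quantities $v(X,\rho_k)+Z\,u(X,\rho_k)$. By (T2) again, we obtain the product of these quantities. Its coefficients of $Z^1$ and $Z^0$ are the required numerator and the denominator $\prod_kv(X,\rho_k)$.

**Step 2: choosing a direction.** Consider $\omega=1+k\mathrm i$ for $0\le k\le n^2$. For any $d=d_1+d_2\mathrm i\ne0$, at most one $k$ satisfies
$$|\mathrm{Re}(\omega d)|=|d_1-kd_2|<|d|/(5n^2).$$
Indeed, two such values of $k$ would give $|d_2|<2|d|/(5n^2)$ and then $|d_1|<3|d|/5$, which is impossible.

Since $|\omega|\le2n^2$, some $\omega$ is therefore *good*: every difference $d$ of roots satisfies $|\mathrm{Re}(\omega d)|\ge\theta|\omega d|$, where $\theta=1/(10n^4)$. The algorithm tries all $\omega$ in parallel. In Steps 3 and 4 we analyse a good one.

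**Step 3: ranking the roots.** Choose a polynomially bounded integer $C$ with $2^{-C}\le|\omega d|\le2^C$ for all nonzero differences $d$. For an integer $M\ge2/\theta$ to be fixed below, put
$$p(z)=\prod_{j=-C}^{C}(2^j+z)^{2M},\qquad s(z)=\frac{p(z)-p(-z)}{p(z)+p(-z)}.$$

Let $z=\omega d$ have positive real part. For $a>0$,
$$\frac{|a-z|^2}{|a+z|^2}=1-\frac{4a\,\mathrm{Re}\,z}{|a+z|^2}\le1.$$
For $a=2^j$ with $a\le|z|\le2a$, this ratio is at most $1-\theta/2$. Thus $|p(-z)/p(z)|\le e^{-\theta M/2}<1/2$. Since $s$ is odd and $s(0)=0$, every difference $d$ satisfies
$$|s(\omega d)-\operatorname{sgn}\mathrm{Re}(\omega d)|\le4e^{-\theta M/2},$$
and the denominator of $s$ does not vanish at $\omega d$.

Define the *rank* of a root $\rho$ as
$$r(\rho)=\sum_k\operatorname{sgn}\mathrm{Re}\big(\omega(\rho-\rho_k)\big)\in\{-n,\dots,n\}.$$
Distinct roots have distinct values of $\mathrm{Re}(\omega\rho)$, and hence distinct ranks. Step 1 computes the rational function $R(X)=\sum_ks(\omega(X-\rho_k))$. At every root $\rho$ its denominator is nonzero, and $|R(\rho)-r(\rho)|\le4ne^{-\theta M/2}$.

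**Step 4: extracting a root.** For $-n\le r\le n$, let $\mathcal L_r$ be the Lagrange polynomial on the nodes $-n,\dots,n$ that is 1 at $r$ and 0 at the other nodes. On the disc $|X|\le n+1$ we have $|\mathcal L_r'|\le(2n+1)^{2n}$. Use Step 1 to compute
$$B_r=\sum_k\rho_k\,\mathcal L_r(R(\rho_k)).$$
Choose a polynomially bounded $M$ with
$$4n^2h(2n+1)^{2n}e^{-\theta M/2}\le\varepsilon':=\varepsilon^n/(2h+1)^n.$$
If $\rho$ has rank $r$ and multiplicity $\mu$, then $|B_r/\mu-\rho|\le\varepsilon'$. It follows that $|P(B_r/\mu)|\le\varepsilon^n$.

**Step 5: filtering.** Form the candidates $\zeta=B_r/\mu$ for all $\omega$, all $r$, and all $1\le\mu\le n$, discarding those with zero denominator. Keep those with $|P(\zeta)|\le\varepsilon^n$.

Each survivor is within $\varepsilon$ of a root, and by Step 4 every root is represented. Two survivors represent the same root exactly when they are within $2\varepsilon$ of each other. The root is real exactly when $|\mathrm{Im}\,\zeta|\le\varepsilon$. Keep the first survivor for each root, and sort the real roots by the real parts of their survivors.

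The algorithm consists of a fixed number of $\mathsf{TC}^0$ stages. ∎

## 4. Short names for real algebraic points

**Proposition 5.** To each nonconstant sparse $H\in\mathbb Z[z_1,\dots,z_m]$ one can associate reals $\alpha_1<\dots<\alpha_\nu$, with $\nu\le2^{\mathrm{poly}(|H|)}$, such that the following hold.

(a) Every connected component of $\{z\in\mathbb R^m:H(z)=0\}$ meets $\{\alpha_1,\dots,\alpha_\nu\}^m$.

(b) The following language SIGN is in $\mathsf{CH}$. An instance consists of $H$, a sparse polynomial $q$, binary indices $j_1,\dots,j_m$, and a sign $\sigma$. It is accepted if all indices lie in $\{1,\dots,\nu\}$ and $\operatorname{sgn}q(\alpha_{j_1},\dots,\alpha_{j_m})=\sigma$.

Replacing $H$ by $H^2$, assume $H\ge0$. Let $D$ be the least odd integer exceeding $\deg H$, and let $K$ be an indeterminate. Put
$$f_i=z_i^D-g_i,\qquad g_i=-K\,\partial_iH,\qquad \mathcal A=\mathbb Z[K][z]/(f_1,\dots,f_m).$$
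The $f_i$ are monic with pairwise coprime leading monomials $z_i^D$, so they form a Gröbner basis. Hence $\mathcal A$ is free of rank $D^m$ over $\mathbb Z[K]$.

Let $\chi_j(K,T)$ be the characteristic polynomial of multiplication by $z_j$ on $\mathcal A$. Let $P_j(T)\ne0$ be the coefficient of the highest power of $K$ occurring in $\chi_j$. Define $\alpha_1<\dots<\alpha_\nu$ to be the real roots of $P=T\prod_jP_j$.

### Proof of (a)

Let $C$ be a component, and put $\psi(z)=\sum_iz_i^{D+1}/(D+1)$. This function is nonnegative and coercive. It attains its minimum $\mu$ over $C$ on a nonempty compact set $C_0$. Choose a compact neighbourhood $U$ of $C_0$ that misses the finitely many other components.

For real $K>0$, let $z^{(K)}$ minimize $\psi+KH$ on $U$. Comparison with a point of $C_0$ gives
$$\psi(z^{(K)})+KH(z^{(K)})\le\mu.$$
Along some sequence $K\to\infty$, the points $z^{(K)}$ converge to a point $z^*\in U$. It satisfies $H(z^*)=0$ and $\psi(z^*)\le\mu$, so $z^*\in C_0$.

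For large $K$ in this sequence, $z^{(K)}$ is therefore interior to $U$. The gradient of $\psi+KH$, which is $(f_1,\dots,f_m)$, vanishes there. By Cayley–Hamilton, $\chi_j(K,z^{(K)}_j)=0$. Dividing by the highest power of $K$ and passing to the limit gives $P_j(z_j^*)=0$ for every $j$. ∎

### A BEST-type formula for traces

Regard each term $c_ez^{\beta_e}$ of $-\partial_iH$ as a rewriting rule $e\colon z_i^D\to Kc_ez^{\beta_e}$. Let $\mathcal E_i$ be the set of these rules, and let $\mathcal E$ be the disjoint union of the $\mathcal E_i$. Write $\mathbf e_i$ for the $i$th unit vector. For a Parikh vector $p\in\mathbb N^{\mathcal E}$, put
$$k_i=\sum_{e\in\mathcal E_i}p_e,\qquad \ell_i=Dk_i\mathbf e_i-\sum_{e\in\mathcal E_i}p_e\beta_e\in\mathbb Z^m.$$
Let $\mathbf L(p)$ be the $m\times m$ matrix whose $i$th row is $\ell_i$ if $k_i>0$, and $D\mathbf e_i$ otherwise.

**Lemma 6.** For $a\in\mathbb N^m$, the trace of multiplication by $z^a$ on $\mathcal A$ is
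$$\operatorname{Tr}(z^a)=\sum_{p:\ \ell_1+\dots+\ell_m=a}\det\mathbf L(p)\;\frac{\prod_{i:k_i>0}(k_i-1)!}{\prod_ep_e!}\;\prod_e(Kc_e)^{p_e}.\tag{1}$$

This has the shape of the word-counting formula of [HKL], with $\mathbf L(p)$ in the role of the Laplacian minor.

*Proof.* Work with formal Laurent series in $z$ over $\mathbb Q[K]$ that have finitely many terms above any given total degree. In this ring,
$$1/f_i=\sum_{k\ge0}g_i^kz_i^{-D(k+1)}.$$
For a polynomial $h$, let $\operatorname{Res}(h)$ be the coefficient of $(z_1\cdots z_m)^{-1}$ in $h/(f_1\cdots f_m)$. For $j\ne i$, the series $1/f_j$ contains no negative power of $z_i$. Thus $\operatorname{Res}(f_ih)=0$, and $\operatorname{Res}$ is a linear functional on $\mathcal A$. Among monomials of degree at most $m(D-1)$, it is 1 on $\prod_iz_i^{D-1}$ and 0 on all others.

Write $f_i(z)-f_i(y)=\sum_jB_{ij}(z,y)(z_j-y_j)$, where
$$B_{ij}=\delta_{ij}\frac{z_i^D-y_i^D}{z_i-y_i}+(\text{terms of degree at most }D-2).$$
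Let $\Delta=\det B=\sum_ka_k(z)b_k(y)$. By the preceding paragraph, applying $\operatorname{Res}$ to $\Delta$ in the $z$ variables gives 1.

By Cramer's rule, $(z_j-y_j)\Delta=0$ in $\mathcal A\otimes\mathcal A$. So $h(z)\Delta=h(y)\Delta$ for every $h$. Applying $\operatorname{Res}$ in $z$ gives $h=\sum_k\operatorname{Res}(ha_k)\,b_k$ in $\mathcal A$. Multiplication by $q$ is therefore the sum of the maps $h\mapsto\operatorname{Res}(qha_k)\,b_k$, and its trace is
$$\sum_k\operatorname{Res}(qa_kb_k)=\operatorname{Res}\big(q\,\Delta(z,z)\big)=\operatorname{Res}\big(q\det(\partial_jf_i)\big).$$

It follows that $\operatorname{Tr}(z^a)$ is the constant term of $z^a\det(z_j\partial_jf_i/f_i)$. Now
$$z_j\partial_jf_i/f_i=D\delta_{ij}+z_j\partial_j\log(1-g_iz_i^{-D}).$$
By the multinomial theorem, the $i$th row of this matrix equals
$$D\mathbf e_i+\sum_{0\ne p\in\mathbb N^{\mathcal E_i}}\frac{(k_i-1)!}{\prod_{e\in\mathcal E_i}p_e!}\prod_{e\in\mathcal E_i}(Kc_e)^{p_e}\;z^{-\ell_i}\,\ell_i.$$
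Multilinearity of the determinant in its rows gives (1). ∎

### Proof of (b)

We need $\operatorname{Tr}(z_j^t)$ for $1\le t\le D^m$. Summing the coordinates of the constraint in (1) gives $\sum_ep_e(D-|\beta_e|)=t$. Since $|\beta_e|<D$, every $p_e$ is at most $D^m$. Each relevant $p$ thus has polynomially many bits, and $\det\mathbf L(p)$ is computable in polynomial time.

Consider the table that lists, for every $p\in\{0,\dots,D^m\}^{\mathcal E}$, the numbers occurring in (1), with $k_i$ and $p_e$ in unary. Its bits are computable in polynomial time, so it is accessible. By (T1) and (T3), the traces are accessible as dense polynomials in $K$. By (T2), so are the $\chi_j$, and hence so is $P$. By Theorem 3 and (T3), the ordered list of the $\alpha_j$ is accessible to any prescribed precision $2^{-2^{\mathrm{poly}}}$.

Let $\lambda$ be the leading coefficient of $P$, and put $\xi=q(\alpha_{j_1},\dots,\alpha_{j_m})$. Then $\lambda^{\deg q}\xi$ is an algebraic integer of degree at most $(\deg P)^m\le2^{\mathrm{poly}}$. All its conjugates have modulus at most $2^{2^{\mathrm{poly}}}$. Its norm is an integer, so either $\xi=0$ or $|\xi|\ge2^{-2^{\mathrm{poly}}}$.

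The gradient of $q$ is bounded by $2^{2^{\mathrm{poly}}}$ within distance 1 of the point. So evaluating $q$ at approximations with sufficiently many bits, still $2^{\mathrm{poly}}$, determines the sign of $\xi$. By (T1) and (T3), this evaluation is accessible. ∎

## 5. From sentences to compact games

A *game* consists of a payoff polynomial $f(u,x_1,\dots,x_N)$ and operators $O_1,\dots,O_N\in\{\max,\min\}$. Its *value function* is
$$V(u)=\mathop{O_1}_{x_1\in I}\cdots\mathop{O_N}_{x_N\in I}f(u,x).$$
This function is continuous and semialgebraic. A *block* is a maximal run of equal operators. Replacing $\max$ by $\exists$ and $\min$ by $\forall$ expresses $V(u)\ge t$ by a formula with the same number of blocks.

**Proposition 7.** Let $\Phi$ be a sentence of length $L$ with $w$ blocks, the first existential. In time $L^{O(w^2)}$ one can compute positive integers $A,B$ in binary and a game with sparse payoff $f(\eta,x_1,\dots,x_N)$ such that:

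- $N\le L^{O(1)}$, and the game has $w$ blocks, the first maximizing;
- its value at $\eta=2^{-A}$ is $0$ if $\Phi$ is false, and at least $2^{-B}$ if $\Phi$ is true.

*Proof.* Define a surjection $\pi\colon I\to\mathbb R$ by $\pi(a)=a/(1-a^2)$ for $|a|<1$ and $\pi(\pm1)=0$. Its graph is quantifier-free definable. Substitute $\pi$ of a new variable for each variable of $\Phi$, and rewrite the quantifiers using $\neg$ and $\exists$. By (G1), we obtain a polynomial $q$ of degree at most 4 and of polynomial size such that $\Phi$ is equivalent to
$$\exists a^{(1)}\,\neg\exists a^{(2)}\cdots\neg\exists a^{(w)}\ \exists z\in\mathbb R^k:\ q(a,z)=0,$$
where each tuple $a^{(j)}$ ranges over a power of $I$.

Let $X_w(a)$ be the statement $\exists z\;q(a,z)=0$. Recursively, let $X_{j-1}(u)$ be the statement $\neg\exists a^{(j)}X_j(u,a^{(j)})$. Then $X_0$ is $\neg\Phi$. We construct value functions $W_j\ge0$, with payoffs $f_j$, such that
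$$X_j(u)\iff\exists\delta\in I\setminus\{0\}:\ W_j(u,\delta)=0.\tag{2}$$

Let $N$ be the number of variables in $a$ and $z$, plus $2w$. Put $\Lambda=(N+2)^{c_0w}$, $d_w=16$, and $d_{j-1}=d_j^{2\Lambda}$. We will have $\deg f_j\le d_j$. To start, (2) holds for
$$W_w(a,\delta)=\min_{z\in I^k}\big(\delta^4q(a,z/\delta)\big)^2,$$
whose payoff is a polynomial of degree at most 16.

Given $W_j$, put $M(u,\delta)=\min_{a^{(j)}}W_j(u,a^{(j)},\delta)$. Then $X_{j-1}(u)$ holds exactly when $M(u,\delta)>0$ for all $\delta\in I\setminus\{0\}$. Let $E=d_j^\Lambda$, an even integer.

*Claim.* If $X_{j-1}(u)$ holds, then some $\eta\in I\setminus\{0\}$ satisfies $M(u,\delta)\ge\eta^2\delta^E$ for all $\delta\in I$.

Fix such a $u$. By (G2), specialized at $u$, the set $\{(\delta,t):M(u,\delta)\ge t\}$ is described by sign conditions on finitely many nonzero real polynomials $Q(\delta,t)$ of degree at most $E$. Each point $(\delta,M(u,\delta))$ is on the boundary of this set, so some $Q$ vanishes there.

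For $\delta\in I\setminus\{0\}$ we have $M(u,\delta)>0$. We may therefore divide each $Q$ by a power of $t$ and assume $Q(\delta,0)\not\equiv0$. There are then constants $C_1,C_2>0$, depending on $u$, such that for all small $\delta\ne0$ and the corresponding $Q$,
$$C_1\delta^E\le|Q(\delta,0)|=|Q(\delta,0)-Q(\delta,M(u,\delta))|\le C_2M(u,\delta).$$
Away from $\delta=0$, compactness bounds $M(u,\cdot)$ below by a positive constant. This proves the claim.

The converse of the claim is immediate. Hence (2) holds for
$$W_{j-1}(u,\eta)=\max_{\delta,s\in I}\ s^2\big(\eta^2\delta^E-M(u,\delta)\big)\ \ge0.$$
Since $s^2\ge0$, this is a value function with payoff $f_{j-1}=s^2(\eta^2\delta^E-f_j)$, in which the operators of $M$ are reversed. The first block of $M$ is minimizing, so after reversal it merges with $\max_{\delta,s}$. By induction, $W_{j-1}$ has $w-j+1$ blocks, the first maximizing. The payoff gains one monomial, its coefficients do not grow, and its degree is at most $E+4\le d_{j-1}$.

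Take $f=f_0$, and let $\tau$ bound the bit length of its coefficients. The function $W_0$ vanishes at $0$ and is nondecreasing in $|\eta|$. So its zero set in $I$ is an interval $[-\eta_0,\eta_0]$. By (2), $\Phi$ is false exactly when $\eta_0>0$. In that case (G2) gives $\eta_0\ge2^{-A}$ for $A=\tau d_0^\Lambda+1$.

Thus $v=W_0(2^{-A})$ is zero if $\Phi$ is false and positive if $\Phi$ is true. Finally, $v$ is a boundary point of
$$\{t:\exists\eta\ (2^A\eta=1\wedge W_0(\eta)\ge t)\}.$$
By (G2), $v>0$ implies $v\ge2^{-B}$ for $B=(A+1)d_0^\Lambda+1$. Since $\log_2d_0=4(2\Lambda)^w=L^{O(w^2)}$, all the data can be written down in the stated time. ∎

### Proof of Theorem 4

Membership in $\Sigma_w\mathbb R$ is clear. For hardness, fix $w$ and apply Proposition 7, replacing $\max$ by $\exists$ and $\min$ by $\forall$. Put $h=2f(g^A,x)-g^B$, evaluated at $g=1/2$. It suffices to express a condition on $x$ that holds when $h\ge2^{-B}$ and fails when $h\le-2^{-B}$.

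By repeated squaring, the monomials of $h$ are computed by polynomially many multiplication gates, say $t$, with all values in $I$. Add variables over $I$ for $g$ and for these gates to the last block. Their defining equations are $2g=1$ and the gate equations. Let $\tilde h$ be the affine function of these variables and $x$ that represents $h$.

If the last block is universal, use the matrix "some defining equation fails, or $\tilde h>0$". This is a disjunction of strict inequalities.

If the last block is existential, also add variables with $0<2\varepsilon_1<1$ and $0<\varepsilon_{j+1}<\varepsilon_j^2$ for $j<J$. Require that $\tilde h>0$ and that every defining equation hold with error strictly less than $\varepsilon_J$. The exact gate values meet the error requirement. Any values that meet it are within $3^t\varepsilon_J$ of the exact ones. A polynomially bounded $J$ therefore forces $|\tilde h-h|<2^{-B}$, as required. ∎

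## 6. From compact games to one equation

### Game values are critical values

Say that a polynomial $F(u,y)$ *generates* $V\colon I^k\to\mathbb R$ if there is a compact box $Y$ such that, for every $u\in I^k$, some $y\in Y$ satisfies
$$\nabla_yF(u,y)=0,\qquad F(u,y)=V(u).$$
The polynomial $F(u,\cdot)$ may have other critical values as well. Every polynomial generates itself, with no variables $y$.

**Lemma 8.** Let $V(u,x)$ be continuous and semialgebraic on $I^k\times I^n$, and let $F(u,x,y)$ generate it. Then both $\max_xV(u,x)$ and $\min_xV(u,x)$ are generated by
$$F^+=F(u,x,y_0)+\sum_{j=1}^n\lambda_j\big(F(u,x,y_j)-F(u,x,y_0)\big)+\sum_{i=1}^n\mu_i(x_i^2+s_i^2-1).$$
Its auxiliary variables are $x,s,\lambda,\mu$ and the $n+1$ copies $y_0,\dots,y_n$ of $y$.

*Proof.* Fix $u$. For $x'\in I^n$, let $Y(x')$ be the nonempty compact set of $y\in Y$ with $\nabla_yF(u,x',y)=0$ and $F(u,x',y)=V(u,x')$. Let $x$ be a maximizer or minimizer of $V(u,\cdot)$, and put $J=\{i:|x_i|<1\}$. Consider the compact set
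$$\Gamma=\big\{(\partial_{x_i}F(u,x,y))_{i\in J}:y\in Y(x)\big\}\subseteq\mathbb R^J.$$

We claim that $0\in\operatorname{conv}\Gamma$. This is trivial if $J$ is empty. If the claim fails, some vector $e$ supported on $J$ has positive inner product with every point of $\Gamma$.

By (G3), choose $y(t)\in Y(x+te)$ semialgebraically for small $t>0$. On some interval $(0,t_0)$ this function is $C^1$, and it has a limit as $t\downarrow0$. By continuity of $V$, the limit lies in $Y(x)$. Because $\nabla_yF$ vanishes along the curve,
$$\frac{d}{dt}V(u,x+te)=\big\langle e,\nabla_xF(u,x+te,y(t))\big\rangle.$$
The right side tends to a positive number as $t\downarrow0$. So $V(u,x+te)>V(u,x)$ for small $t>0$. The same argument along $-e$ gives $V(u,x-te)<V(u,x)$. Then $x$ is neither a maximizer nor a minimizer, a contradiction. This proves the claim.

By Carathéodory's theorem, there are $y_0,\dots,y_n\in Y(x)$ and convex weights $\lambda_0,\dots,\lambda_n$ such that
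$$g=\sum_{j=0}^n\lambda_j\nabla_xF(u,x,y_j)$$
has $g_i=0$ for all $i\in J$. Put $s_i=\sqrt{1-x_i^2}$ and $\mu_i=-x_ig_i/2$. At this point $F^+=V(u,x)$, and the derivatives of $F^+$ in $y_j$, $\lambda_j$ and $\mu_i$ vanish. For each $i$, either $g_i=0$ or $s_i=0$, so also
$$\partial_{x_i}F^+=g_i(1-x_i^2)=0,\qquad \partial_{s_i}F^+=-x_ig_is_i=0.$$
Finally, $\nabla_xF$ is bounded on $I^{k+n}\times Y$. All the chosen coordinates are therefore bounded independently of $u$. ∎

### Finitely many moves suffice

Take the game of Proposition 7. Let $V_i(\eta,x_1,\dots,x_i)$ be its value after $i$ moves, so that $V_N=f$. Apply Lemma 8 once for each block of the remaining moves. This gives a sparse polynomial $F_i(\eta,x_1,\dots,x_i,y)$ generating $V_i$.

Each application multiplies the numbers of variables and monomials by $O(N)$, and replaces a degree bound $d$ by $\max(d+1,3)$. There are at most $w$ applications for each $i$. So all the $F_i$ are computed in time $L^{O(w^2)}$.

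Fix $\eta=2^{-A}$ and suppress it from the notation. Put $\gamma=2^{-B}$. Let $d$ bound the degrees of the $F_i$, and let $n$ bound their numbers of auxiliary variables. By (G3), for every $u\in I^{i-1}$, the polynomial $(t,y)\mapsto F_i(u,t,y)$ has at most $\kappa=(2d)^{n+1}$ critical values.

Let $b=\lceil\log_2(3N(\kappa+2))\rceil$, which is $L^{O(w^2)}$, and define the grid
$$\mathcal G=\{\gamma k/2^b:k=0,\dots,2^b-1\}.$$
Every open subinterval of $[0,\gamma]$ of length $\gamma/(3N)$ contains more than $\kappa$ points of $\mathcal G$.

Define the set of *legal moves* at position $u\in I^{i-1}$ by
$$S_i(u)=\{0\}\cup\big\{t\in I:\exists y\ \ \nabla_yF_i(u,t,y)=0,\ \ F_i(u,t,y)\in\mathcal G,\ \ \partial_tF_i(u,t,y)\ne0\big\}.$$
In the *restricted game*, the players Max and Min move in the original order and must choose $x_i\in S_i(x_1,\dots,x_{i-1})$. Max wins if $f(x)>\gamma/2$, and otherwise Min wins.

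**Lemma 9.** Every $S_i(u)$ is finite. Max has a winning strategy in the restricted game if and only if $\Phi$ is true.

*Proof.* Suppose the semialgebraic set $S_i(u)$ is infinite. Then it contains an interval avoiding 0. By (G3), on a subinterval there is a $C^1$ choice of witnesses $y(t)$. The function $F_i(u,t,y(t))$ is continuous with values in the finite set $\mathcal G$, so it is constant. But its derivative is $\partial_tF_i\ne0$, a contradiction.

Suppose $\Phi$ is true, so that $V_0\ge\gamma$. Put $\gamma_i=\gamma(1-i/(3N))$. We show that Max can maintain $V_i\ge\gamma_i$. A move of Min cannot decrease the value. If Max moves at position $u\in I^{i-1}$, then $\max_tV_i(u,t)\ge\gamma_{i-1}$. Choose a level $\ell\in\mathcal G\cap(\gamma_i,\gamma_{i-1})$ that is not a critical value of $F_i(u,\cdot,\cdot)$.

If $V_i(u,0)\ge\ell$, Max plays $0$. Otherwise, the intermediate value theorem gives $t\in I$ with $V_i(u,t)=\ell$. Since $F_i$ generates $V_i$, some $y$ satisfies $\nabla_yF_i(u,t,y)=0$ and $F_i(u,t,y)=\ell$. Since $\ell$ is not a critical value, $\partial_tF_i(u,t,y)\ne0$. So $t$ is legal, and Max plays it. The final payoff is at least $2\gamma/3$, and Max wins.

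If $\Phi$ is false, then $V_0=0$. By the symmetric argument, Min can maintain $V_i\le\gamma i/(3N)$. The final payoff is at most $\gamma/3$, and Min wins. ∎

The definition of a legal move is purely existential. This lets one equation describe all plays.

**Lemma 10.** In time $L^{O(w^2)}$ one can compute a nonconstant sparse $H\in\mathbb Z[z_1,\dots,z_m]$ whose real zero set projects, on its first $N+1$ coordinates, onto the finite set
$$\Pi=\{(x,\,2f(x)-\gamma):x\text{ is a complete legal play}\}.$$

*Proof.* Introduce a variable $g$, and write $g^A$ for $\eta$ and $g^B$ for $\gamma$. Take the equations $2g=1$ and $x_{N+1}=2f(x)-\gamma$. For each $i\le N$, take fresh variables $y,a,a',e_0,\dots,e_{b-1}$ and add the equations
$$x_i^2+a^2=1,\qquad e_k^2=e_k\quad(0\le k<b),$$
$$x_i\nabla_yF_i=0,\qquad x_i\Big(2^bF_i-\gamma\sum_k2^ke_k\Big)=0,\qquad x_i\,(a'\,\partial_{x_i}F_i-1)=0.$$
These are solvable in the fresh variables exactly when $x_i\in S_i(x_1,\dots,x_{i-1})$. Move all terms of each equation to one side, and let $H$ be the sum of the squares. The set $\Pi$ is finite by Lemma 9. ∎

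## 7. Removing the alternations

We need Toda's argument with an explicit dependence on the number of blocks.

**Lemma 11.** For every $\mathcal O\in\mathsf C_k\mathsf P$ there is a language $\mathcal U\in\mathsf C_{k+2}\mathsf P$ such that statements
$$Q_1y_1\in\{0,1\}^s\cdots Q_wy_w\in\{0,1\}^s:\ (x,y_1,\dots,y_w)\in\mathcal O$$
many-one reduce to $\mathcal U$ in time $(|x|+s+w)^{O(w)}$. Here $s,w\ge1$ and the quantifiers $Q_i$ are part of the input.

*Proof.* We use the Valiant–Vazirani lemma [VV]. If $S\subseteq\{0,1\}^s$ and $2^{r-2}\le|S|\le2^{r-1}$, then the solution set of $r$ uniformly random affine equations over $\mathbb F_2$ meets $S$ in exactly one point with probability at least $1/8$.

For each $r=2,\dots,s+1$, draw $8(sw+2)$ such solution sets independently. Let $\mathcal F$ be the resulting list. For a fixed nonempty $S$, the probability that no member of $\mathcal F$ meets $S$ in exactly one point is at most $e^{-(sw+2)}$.

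To each prefix $(y_1,\dots,y_{i-1})$, associate its set of witnesses $y_i$ if $Q_i=\exists$, and its set of counterexamples if $Q_i=\forall$. There are at most $2^{sw}$ prefixes. So with probability greater than $3/4$, each nonempty associated set meets some member of $\mathcal F$ in exactly one point.

Let $G_w$ be the indicator of $(x,y_1,\dots,y_w)\in\mathcal O$. Define functions of the shorter prefixes by
$$G_{i-1}=\begin{cases}1+\prod_{Z\in\mathcal F}\Big(1+\sum_{y_i\in Z}G_i\Big)&\text{if }Q_i=\exists,\\[4pt]\prod_{Z\in\mathcal F}\Big(1+\sum_{y_i\in Z}(1+G_i)\Big)&\text{if }Q_i=\forall.\end{cases}$$
On the good event, downward induction shows that $G_i$ is odd exactly when the statement remaining after $y_1,\dots,y_i$ is true.

Implement sums by nondeterministic branching and products by sequential execution. Then $G_0$ is the number of accepting paths of one fixed nondeterministic machine with oracle $\mathcal O$. Its running time is $|\mathcal F|^w\,\mathrm{poly}(|x|,s,w)$.

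The reduction pads the description of the statement to this length. Let $\mathcal U$ consist of the correctly padded descriptions for which $G_0$ is odd for a majority of the random choices. Then
$$\mathcal U\in\mathsf{PP}^{\oplus\mathsf P^{\mathcal O}}\subseteq\mathsf{PP}^{\mathsf{PP}^{\mathcal O}}\subseteq\mathsf C_{k+2}\mathsf P.\qquad∎$$

### Proof of Theorem 1

Adding a dummy block if necessary, assume that $\Phi$ starts with $\exists$. Compute $H$ by Lemma 10, and let $\alpha_1,\dots,\alpha_\nu$ be as in Proposition 5.

Since $\Pi$ is finite, each connected component of the zero set of $H$ projects to a single point of $\Pi$. By Proposition 5(a), $\Pi$ is therefore exactly the projection of those zeros whose coordinates are all among the $\alpha_j$.

So every legal move is one of the $\alpha_j$, and the players may announce indices instead of reals. Every legal partial play extends to a complete one, because $0$ is always legal. Hence indices $j_1,\dots,j_i$ describe a legal partial play exactly when they extend to valid indices $j_1,\dots,j_m$ with
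$$H(\alpha_{j_1},\dots,\alpha_{j_m})=0.$$
Max wins a complete legal play exactly when it has such an extension with $\alpha_{j_{N+1}}>0$. Both conditions are in $\mathsf{NP}^{\mathrm{SIGN}}$.

Define a language $\mathcal O$ as follows. Its input consists of $H$, the list saying which player makes each of the $N$ moves, and indices $j_1,\dots,j_N$. It accepts if the first illegal move is Min's, or if all moves are legal and Max wins, using the tests above. Then $\mathcal O\in\mathsf P^{\mathsf{NP}^{\mathrm{SIGN}}}\subseteq\mathsf{CH}$. This is a single language, independent of $\Phi$ and $w$, so it lies in $\mathsf C_k\mathsf P$ for an absolute constant $k$.

Quantify Max's indices existentially and Min's universally. By Lemma 9, the resulting Boolean statement with matrix $\mathcal O$ is equivalent to $\Phi$. It has at most $w+1$ blocks. Both $H$ and the index strings in each block, padded to a common length, have $L^{O(w^2)}$ bits.

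Lemma 11 reduces this statement in time $L^{O(w^3)}$ to a fixed language $\mathcal U\in\mathsf C_{k+2}\mathsf P$. Taking $c=k+2$ completes the proof. ∎
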